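\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}{\,\lrcorner\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\wedge}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newtheorem{ede}{Definition}[section]
\newtheorem{ath}[ede]{Theorem}
\newtheorem{epr}[ede]{Proposition}
\newtheorem{elem}[ede]{Lemma}

\title{Nearly K\"ahler Structures on $2$-Connected Six-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $b\ge3$ the connected sum of $b$ copies of $S^3\times S^3$ carries infinitely many non-homothetic strictly nearly K\"ahler structures. Consequently every closed $2$-connected $6$-manifold, except possibly the one with $b_3=4$, is nearly K\"ahler and admits an Einstein metric of positive scalar curvature.

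\medskip\noindent
2020 {\it Mathematics Subject Classification}: Primary 53C25, 53C29, 53C15.

\medskip\noindent
{\it Keywords:} Gray manifolds, $G_2$ cones, collapse, gravitational instantons
\end{abstract}

\maketitle

\section{Introduction}

An almost Hermitian manifold $(M,g,J)$ is nearly K\"ahler if $\nabla J$ is skew-symmetric. By Nagy's splitting theorem \cite{na}, the compact simply connected ones are products of K\"ahler manifolds, homogeneous spaces, twistor spaces and $6$-dimensional factors. In dimension $6$ the non-K\"ahler ones are Einstein, and they are the links of the cones with holonomy in $G_2$ \cite{ba}.

\begin{ede}
A {\em Gray structure} on a closed $6$-manifold is an $\mathrm{SU}_3$ structure $(g,J,\omega,\psi^\pm)$ with $d\omega=3\psi^+$ and $d\psi^-=-2\omega^2$. Equivalently, it is a strictly nearly K\"ahler structure with $\mathrm{Ric}=5g$.
\end{ede}

The basic question is which manifolds carry such structures. There are four simply connected homogeneous examples \cite{bu}. Moroianu, Nagy and Semmelmann \cite{mns} studied whether a Gray structure can be deformed, and identified its infinitesimal deformations with the co-closed primitive $(1,1)$-forms $\beta$ such that $\Delta\beta=12\beta$. The homogeneous examples then turned out to be rigid \cite{ms,f1}. Foscolo and Haskins \cite{fh} found one inhomogeneous structure on $S^6$ and one on $S^3\times S^3$. To our knowledge these six are the only simply connected examples in the literature (see also \cite{fhn2}), and they all have $b_3\le2$.

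The aim of this paper is to treat the existence problem for $2$-connected manifolds. A closed $2$-connected $6$-manifold is diffeomorphic to $\#_b(S^3\times S^3)$ for some $b\ge0$ \cite{wa}. We show that {\em for every $b\ne2$ it carries a Gray structure, and for $b\ge3$ infinitely many} (Theorem \ref{main}). These manifolds were known to have metrics of positive Ricci curvature \cite{sy}, but we know of no earlier Einstein metric on them for $b\ge2$.

We start from a Gray manifold with a free circle action, shrink the circles, and insert Taub--NUT and Atiyah--Hitchin spaces along surfaces in the quotient (Theorem \ref{glue}). The eigenvalue $12$ of \cite{mns} governs this problem too, but now it is its absence that yields new structures. We apply the construction twice, beginning with $S^3\times S^3$.

The underlying picture is that of D6-branes and orientifold planes in M-theory \cite{sen,gu}. The closest mathematical precedents are Foscolo's collapse of K3 metrics \cite{f2}, the collapsed $G_2$ metrics of Foscolo, Haskins and Nordstr\"om \cite{fhn}, and the gluing of families of Eguchi--Hanson spaces by Joyce and Karigiannis \cite{jk}. The form in which we write the nonlinear equation is adapted from Joyce \cite[\S10.3]{jo}.

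\section{Preliminaries}

Let $M$ be a closed $6$-manifold. On $\R\times M$ we write $r=\exp t$. A form has {\em weight} $w$ if $\mathcal L_{\partial_t}$ multiplies it by $w$; its norms are taken on the slice $t=0$. A closed form $\gamma$ of weight $w\ne0$ equals $d(\partial_t\ip\gamma)/w$. Gray structures correspond to the torsion-free conical $G_2$ structures
$$\Phi_0=r^3(dt\w\omega+\psi^+),\qquad \Psi_0=r^4(\tfrac12\omega^2-dt\w\psi^-).$$
Their fundamental form is co-closed, with $\Delta\omega=12\omega$.

Let $g$ be any metric on $M$ and $\star$ the Hodge operator of $r^2(dt^2+g)$. Let $\Psi$ be a closed $4$-form of weight $4$, and define a co-closed form $\omega_\Psi$ by $\Psi|_{t=0}=*\omega_\Psi$. For $a=d(r^3\beta)$ and $e=r^4(*e_2-dt\w*e_3)$, comparing $dt$-components gives
\begin{equation}\label{c3}
d(\star a-e)=c\,dt\w\Psi\iff(\delta d-12)\beta+c\,\omega_\Psi=\delta e_3-4e_2 .
\end{equation}
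In the same way, for a $1$-form $\alpha$, a function $f$ and a constant $c$,
\begin{equation}\label{c2}
\begin{aligned}
d(\star d(r\alpha)-e)=0&\iff(\delta d-4)\alpha=\delta e'+e'',\\
d(\star(c\,dt+df)-e)=0&\iff\Delta f-5c=\delta e'+e'',
\end{aligned}
\end{equation}
where $e$ has the appropriate degree and weight, and $e',e''$ are fixed multiples of the duals of its two components.

For a positive $3$-form $\Phi$ put $\Theta(\Phi)=*_\Phi\Phi$. By \cite[Prop. 10.3.5]{jo},
\begin{equation}\label{theta}
\Theta(\Phi+a)=(1+f)\Theta(\Phi)+\alpha\w\Phi-*_\Phi a+F(a),
\end{equation}
where $f\Phi=\frac73\pi_1a$, $\alpha\w\Phi=2*_\Phi\pi_7a$, and $F$ vanishes to second order at $0$. If $d\Phi=0$ then $\pi_7d\Theta(\Phi)=0$ \cite{br}. Moreover, if a $1$-form $\gamma$ and a $2$-form $\beta$ satisfy $\pi_7(\gamma\w\Theta(\Phi)+\beta\w\Phi)=0$, then $\gamma$ is a fixed multiple of the vector corresponding to $\pi_7\beta$. Hence, for universal constants $c_i$,
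\begin{equation}\label{alg}
*_\Phi\gamma=c_1\,\beta\w\Theta(\Phi),\qquad *_\Phi\beta=c_2\,\beta\w\Phi+c_3\,\gamma\w\Theta(\Phi).
\end{equation}

\begin{elem}\label{cone}
A torsion-free $G_2$ structure $\Phi$ of weight $3$ on $\R\times M$ is the cone over a Gray structure on $M$. This structure is invariant under the diffeomorphisms of $M$ preserving $\Phi$. If $g_\Phi$ is $(1+o(1))$-bi-Lipschitz to $r^2(dt^2+g)$, the Gray metric is $(1+o(1))$-bi-Lipschitz to $g$.
\end{elem}
\begin{proof}
The metric $g_\Phi$ is Ricci-flat, and its completion adds one point at $t=-\infty$. The distance $R$ to this point has weight $1$. Laplacian comparison along minimizing segments gives $\operatorname{div}(R^{-6}\nabla R)\le0$ as a distribution. The form $R^{-6}\nabla R\ip\mathrm{vol}$ has weight $0$, so it descends to the closed manifold $(\R/\Z)\times M$, and equality must hold. Thus $R$ is smooth, and Bochner's formula gives $\operatorname{Hess}(R^2/2)=g_\Phi$. So we have a cone over $\{R=1\}$, which we identify with $M$ along the $t$-lines. The last statement follows from $|dR|=1$ and $\partial_tR=R\approx r$.
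\end{proof}

We next describe two hyperk\"ahler $4$-manifolds. Throughout, $(i,j,l)$ is a cyclic permutation of $(1,2,3)$. The Gibbons--Hawking structure of {\em charge} $q$ lives on a circle bundle with connection $\theta$ over $\{x\in\R^3\setminus0: V>0\}$:
$$V=1+\frac q{2|x|},\qquad d\theta=*dV,\qquad\omega_i=dx_i\w\theta+V\,dx_j\w dx_l .$$
Its metric is $V|dx|^2+V^{-1}\theta^2$. We denote by $\iota$ the rotation of the circles by $\pi$.

For $q=1$, adding a point gives the {\em Taub--NUT space} $\mathbb C^2$, with its $\mathrm U_2$ action and the Hopf map $x$.

For $q=-2$ we use the simply connected {\em Atiyah--Hitchin space} \cite{ah,gm}. It carries an action of $\SO_3\times\{1,\iota\}$, where $\SO_3$ rotates the $\omega_i$ and $\iota$ fixes them. The principal orbits consist of the oriented frames $(v_1,v_2,v_3)$ modulo $(v_1,v_2,v_3)\sim(v_1,-v_2,-v_3)$. The map $v_1$ is a deformation retraction onto a $2$-sphere, the {\em bolt}. Up to terms decaying exponentially with all derivatives, the end is the quotient of the structure of charge $-2$ by an involution covering $x\mapsto-x$. There $x=\pm|x|v_3$, and the circle rotates $v_1,v_2$. We cut off $|x|$ near the bolt, so that $x$ is an equivariant map to $\R^3/\pm$ defined everywhere.

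Let $Z$ be either space, and put $\rho=1+|x|$. Its curvature is $O(\rho^{-3})$. Its $L^2$ harmonic forms are the multiples of one anti-self-dual $2$-form $\varpi$ \cite{hi,hhm}. On Taub--NUT space $\varpi=d(V^{-1}\theta)$, and on Atiyah--Hitchin space $\iota^*\varpi=-\varpi$.

\begin{elem}\label{prim}
There is an equivariant triple of smooth $1$-forms $\vartheta_i$ on $Z$ with $\omega_i=dx_j\w dx_l+d\vartheta_i$, equal up to exponentially decaying terms to
\begin{equation}\label{vt}
x_i\theta+\frac q{2|x|}(x_jdx_l-x_ldx_j).
\end{equation}
Moreover $\mathrm{vol}_Z=\frac13\sum d\vartheta_i\w dx_j\w dx_l+d\kappa$, where $\kappa=\frac16\sum\vartheta_i\w d\vartheta_i$.
\end{elem}
\begin{proof}
The differential of (\ref{vt}) is $dx_i\w\theta+\frac q{2|x|}dx_j\w dx_l$. For $q=1$ this is a flat K\"ahler form on $\mathbb C^2$, and (\ref{vt}) is its radial primitive, which is smooth. For $q=-2$, cut off (\ref{vt}). The remaining error $(\alpha_i)$ is closed, equivariant and exponentially decaying. By Cartan's formula it has the primitive $\pm\frac12(K_j\ip\alpha_l-K_l\ip\alpha_j)$, where the $K_i$ generate $\SO_3$. Finally, $\mathrm{vol}_Z=\frac16\sum\omega_i^2$.
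\end{proof}

\begin{elem}\label{fibre}
Let $\Pi$ be the orthogonal projection onto $\varpi$ in $L^2(\rho^{-2}\mathrm{vol}_Z)$, and $D_Z=d+\delta$. Every form $u$ in the $L^2$ domain of $D_Z$ satisfies $\|\rho^{-1}(u-\Pi u)\|_2\le C\|D_Zu\|_2$.
\end{elem}
\begin{proof}
Let $\mathcal H$ be the completion of the compactly supported forms for $\|\nabla u\|_2$. Hardy's inequality on the end gives $\|u/\rho\|_2\le C\|\nabla u\|_2$. The curvature term in the Weitzenb\"ock formula is therefore compact on $\mathcal H$, so $D_Z:\mathcal H\to L^2$ has closed range. It remains to identify its kernel.

The curvature term vanishes except on anti-self-dual $2$-forms, so an element $u$ of the kernel is a closed form of that type. Elliptic estimates on local covers give $|u|\le C\rho^{-1/2}$. The refined Kato inequality $|\nabla u|^2\ge\frac32|d|u||^2$ \cite{se} gives $\Delta|u|^{1/2}\le C\rho^{-3}|u|^{1/2}$. Comparison with $|x|^{-9/10}$ yields $|u|\le C\rho^{-9/5}$. So $u\in L^2$, and $u$ is a multiple of $\varpi$.
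\end{proof}

We write $Z_\eps$ for $Z$ with lengths multiplied by $\eps$. Then $x,\theta,\rho$ are multiplied by $\eps$, and $\vartheta$ by $\eps^2$. Lemma \ref{fibre} holds on $Z_\eps$ with the same constant.

\section{Collapsed $G_2$ structures}

Let $M$ be a simply connected Gray manifold with a free action of $S^1$ by automorphisms. Let $U$ be the generator, $Q=M/S^1$, and $\theta_0$ the metric connection form. Let $G$ be a compact group of automorphisms containing $S^1$ as a normal subgroup, and define $\sgn:G\to\{\pm1\}$ by $\gamma_*U=\sgn(\gamma)U$.

A closed embedded surface $\Sigma\subset Q$ is {\em horizontal} if the horizontal lifts of its tangent planes are $J$-invariant. It inherits a metric and an orientation. If an involutive automorphism reverses $U$, its fixed set in $Q$ is horizontal. Indeed, its fixed set in $M$ is a holomorphic curve orthogonal to $U$.

Let $N$ be the normal bundle of $\Sigma$, with the fibre metric $|U|^{-2}g$, and identify a disc bundle in $N$ with a tube around $\Sigma$ by the exponential map. The tangent spaces of $L=\R\times\Sigma$ lift to associative planes. So for one orientation of $N$, and oriented orthonormal coordinates $x_i$ on it, we have along $L$
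\begin{equation}\label{nf}
\begin{aligned}
\Phi_0&=\lambda_1\w\lambda_2\w\lambda_3-H^2\textstyle\sum\lambda_i\w\omega_i,\\
\Psi_0&=H^4\,\mathrm{vol}-H^2\textstyle\sum\lambda_j\w\lambda_l\w\omega_i .
\end{aligned}
\end{equation}
Here $H=r|U|$, $(\lambda_i)$ is an orthonormal coframe of $L$, $\omega_i=dx_i\w\theta_0+dx_j\w dx_l$ and $\mathrm{vol}=\frac12\omega_1^2$.

\begin{ede}\label{data}
{\em Gluing data} consist of:
\begin{itemize}
\item a $G$-invariant horizontal surface $\Sigma=\Sigma_0\sqcup\Sigma_1$. Either $\Sigma_0=\emptyset$ (the {\em cyclic case}), or $\Sigma_0$ is the non-empty fixed set of an involution $\sigma\in G$ which reverses $U$ and is central in $G/S^1$ (the {\em dihedral case});
\item a circle bundle $P\to Q\setminus\Sigma$ of charge $-2$ around $\Sigma_0$ and $1$ around $\Sigma_1$, with $\gamma^*P\cong P^{\sgn\gamma}$ for all $\gamma\in G$.
\end{itemize}
They are {\em non-degenerate} if
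\begin{itemize}
\item[(N1)] every $G$-invariant co-closed $2$-form on $M$ with $\Delta\beta=12\beta$ is a multiple of $\omega$;
\item[(N2)] no function $f\ne0$ on $\Sigma_1$ satisfies both $\Delta f=12f$ and $\gamma^*f=\sgn(\gamma)f$ for all $\gamma\in G$.
\end{itemize}
\end{ede}

By the exact sequence of the pair $(Q,Q\setminus\Sigma)$, bundles with these charges exist if and only if $[\Sigma_1]=2[\Sigma_0]$ in $H_2(Q;\Z)$. They then form an affine space over $H^2(Q;\Z)$.

Fix gluing data and an invariant metric connection on $N$. This connection extends $*d(q/2|x|)$ to a closed form on $N\setminus0$, a multiple of the curvature of the vertical tangent bundle of the sphere bundle. Choose a connection $A$ on $P$ whose curvature differs from this form near $\Sigma$ by a smooth form. By averaging, we may assume $\gamma^*dA=\sgn(\gamma)dA$.

For a positive integer $k$ put $\eps=1/k$. The circle bundle $(M/\Z_k)\otimes P$ has the connection form $\theta_\eps=\theta_0+\eps A$, of period $2\pi\eps$. As $Q\setminus\Sigma$ is simply connected, each element of $G/S^1$ has a circle of lifts preserving the connection.

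In radial gauge, the part of this bundle over the punctured tube is a bundle of Gibbons--Hawking spaces over $\Sigma$, with a connection. We use this connection to extend forms from the fibres. Then $\theta_\eps=\theta+a_\eps$, where $a_\eps$ is a smooth $1$-form on the tube which is affine in $\eps$ and vanishes along $\Sigma$.

We fill in the fibres over $\Sigma_1$ as in Taub--NUT space. In the cyclic case this defines a closed manifold $M_k$, acted on by the group $G_k$ of all lifts.

In the dihedral case we also choose a lift $\hat\sigma$ of $\sigma$. It is an involution, as one sees over $\Sigma_0$. It reduces the structure group there to $\SO_3\times\{1,\iota\}$. We divide by $\hat\sigma$ and replace the fibres over $\Sigma_0$ by Atiyah--Hitchin spaces, obtaining $M_k$. Now $G_k$ is the group of lifts commuting with $\hat\sigma$. It contains $\iota$ and surjects onto $G/S^1$.

In both cases a neighbourhood of $\Sigma$ has been replaced by a bundle of large balls in $Z_\eps$. The maps $x$ define a projection $\pi$ from $M_k$ to $Q$ or $Q/\sigma$. We extend $\rho=\eps+|x|$ to a function comparable to $1$ outside the tube, and call $\{\rho\le C_0\eps\}$ the {\em core}, for a large fixed $C_0$. Outside the core we identify circle-invariant tensors on $M$ and on $M_k$ (or its double cover) by replacing $\theta_0$ with $\theta_\eps$.

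Estimates will be made in the following charts. Trivialize the $Z_\eps$-bundle near $y_0\in\Sigma$ so that its connection form vanishes at $y_0$. Rescale $t$, $y-y_0$ and $Z_\eps$ by $1/s$, and tensors accordingly. The choice $s=\eps$ covers the core. For larger $s$ we unwrap the circle and obtain charts of fixed size covering $\{|x|\approx s\}$, in which the fibre is $Z_\mu$ with $\mu=\eps/s$. Outside the tube we only unwrap the circle. A tensor is $O(\eps^a\rho^b)$ if this bound holds for each of its $C^m$ norms in these charts.

\begin{epr}\label{approx}
For non-degenerate data and large $k$, there are $G_k$-invariant closed forms $\Phi,\Psi$ of weights $3,4$ on $\R\times M_k$, with $\Phi$ positive, and an invariant metric $g_k$ on $M_k$, such that
$$\Theta(\Phi)-\Psi=O(\eps^2\rho^{-5/4}),\qquad g_\Phi-r^2(dt^2+g_k)=O(\eps^{3/4}).$$
On the tube $g_k=g_\Sigma+|U|^2g_{Z_\eps}+O(\rho)$. Outside the core $g_k=g+O(\eps/\rho)$ and $\Psi=\Psi_0+O(\eps/\rho)$.
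\end{epr}
\begin{proof}
{\em Step 1: transplanting closed forms.} Let $\gamma$ be a smooth $G$-invariant closed form of non-zero weight on $\R\times M$, such that the basic form $U\ip\gamma$ pulls back to zero on $L$. Apply the radial homotopy formula in $N$, cut off, and contract the remainder with $\partial_t$. This gives
$$U\ip\gamma=-d\ell,\qquad\ell=\ell'+\textstyle\sum x_i\ell_i,$$
where $\ell'$ vanishes near $L$ and the $\ell_i$ are supported in the tube. The form $\gamma_b=\gamma-d(\theta_0\w\ell)$ is closed and basic. We set
$$\T\gamma=\pi^*\gamma_b+d\Big(\theta_\eps\w\ell'+\sum(\vartheta_i+\pi^*(x_ia_\eps))\w\pi^*\ell_i\Big).$$
This form is smooth, closed and $G_k$-invariant. (Near $\Sigma_0$ the forms $\gamma_b$, $x_ia_\eps$ and $\ell_i$ are $\sigma$-invariant, so their pull-backs make sense.)

In the charts, $\T\gamma$ depends smoothly on $(s,\mu,y_0)$ up to $s=0$ and $\mu=0$, and by (\ref{vt}) it equals $\gamma$ for $\mu=0$. So it is $O(1)$, and $\T\gamma=\gamma+O(\eps/\rho)$ outside the core.

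By (\ref{nf}) this applies to $\Phi_0$ and $\Psi_0$. Along $L$ the homotopy formula gives $\ell_i=-H^2\lambda_i$ for $\Phi_0$, and $\ell_i=\frac13H^4dx_j\w dx_l-H^2\lambda_j\w\lambda_l$ for $\Psi_0$. With a cut-off function $\chi$ of the tube, put
$$\Phi'=\T\Phi_0,\qquad\Psi'=\T\Psi_0+d(\chi H^4\kappa).$$
By Lemma \ref{prim}, at $s=0$ these are the forms (\ref{nf}) built from the hyperk\"ahler structure of the fibre. At $\mu=0$ they are $\Phi_0$ and $\Psi_0$. Hence $\Phi'$ is positive when $\eps=s\mu$ is small, and $e'=\Theta(\Phi')-\Psi'$ vanishes for $s=0$ and for $\mu=0$. Taylor's formula gives $e'=O(\eps)$, and outside the core
$$e'=\eps e_1+O(\eps^2/\rho).$$
Here $e_1$ is a $G$-invariant form on $\R\times M$, defined off the preimage $\tilde\Sigma$ of $\Sigma$, whose coefficients are smooth in polar coordinates around $\tilde\Sigma$.

Let $g_k$ be the restriction of $g_{\Phi'}$ to $t=0$. The same argument gives $g_{\Phi'}-r^2(dt^2+g_k)=O(\eps)$ and the two stated descriptions of $g_k$.

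{\em Step 2: the linear equation on $M$.} By (N1) and (\ref{c3}) there are an invariant closed $3$-form $a_1$ of weight $3$ and a constant $c$ with $d(\star a_1-e_1)=c\,dt\w\Psi_0$. Explicitly, the exact part of $\beta$ is that of $e_2/3$, and its co-closed part is given by the generalized inverse of $\Delta-12$. So $a_1$ is obtained from $e_1$ by a pseudodifferential operator of order $0$.

Put $b_1=D\Theta(a_1)+e_1$. By (\ref{theta}),
$$db_1=(df-c\,dt)\w\Psi_0+d\alpha\w\Phi_0 .$$
Linearizing the identity $\pi_7d\Theta=0$ gives $\pi_7dD\Theta(a_1)=0$, and also $\pi_7de_1=0$ off $\tilde\Sigma$. The latter holds across $\tilde\Sigma$, since $e_1$ is bounded and the codimension is $3$. By (\ref{alg}) the closed forms $df-c\,dt$ and $d\alpha$ are co-closed. They vanish by (\ref{c2}), because $\mathrm{Ric}=5g$ excludes the eigenvalue $4$ on $1$-forms. Thus $b_1$ is closed.

All iterated derivatives of $e_1$ along vector fields tangent to $\tilde\Sigma$ lie in $L^p$ for every $p<\infty$. Commutators with vector fields preserve the order of a pseudodifferential operator, so the same holds for $a_1$ and $b_1$.

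If $\beta=\beta'+d\beta''$ is the Hodge decomposition, with $\beta',\beta''$ co-closed, then $d(r^w\beta)$ has the primitive $r^w(\beta'-w\,dt\w\beta'')$. This primitive is one derivative smoother than $(\beta,d\beta)$. So $a_1$ and $b_1$ have primitives all of whose derivatives along such vector fields lie in $W^{1,p}$. These primitives are H\"older continuous of every exponent less than $1$, and their values along $\tilde\Sigma$ are smooth. Subtracting smooth invariant extensions of these values and interpolating, we get
$$a_1=a^s+d\eta,\qquad b_1=b^s+d\zeta,\qquad|\nabla^m\eta|+|\nabla^m\zeta|\le C_m|x|^{3/4-m},$$
with $a^s$ and $b^s$ smooth and closed.

{\em Step 3: moving the surface.} We may add $(\mathcal L_X\Phi_0,\mathcal L_X\Psi_0)$ to both $(a_1,b_1)$ and $(a^s,b^s)$, for any invariant vector field $X$ commuting with $\partial_t$. We choose $X$ so that $U\ip a^s$ and $U\ip b^s$ pull back to zero on $L$. Over $\Sigma_0$ this is automatic, as both forms are odd under $\sigma$.

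Over $\Sigma_1$ we follow McLean's computation \cite{mc}. By (\ref{nf}), a normal field $X$ changes the two pull-backs by $d\lambda$ and $d*_L\lambda$, where $\lambda=H^2\sum X_i\lambda_i$ is an arbitrary equivariant $1$-form of weight $3$. The first pull-back is closed, hence exact, so we can cancel it. We may still add $d(r^3f)$ to $\lambda$, and
$$d*_Ld(r^3f)=r^4(12f-\Delta f)\,dt\w\mathrm{vol}_\Sigma .$$
By (N2) the second pull-back can be cancelled as well.

Finally, let $\chi_\eps$ vanish on the core and equal $1$ for $\rho\ge2C_0\eps$, and set
$$\Phi=\Phi'+\eps\big(\T a^s+d(\chi_\eps\eta)\big),\qquad\Psi=\Psi'+\eps\big(\T b^s+d(\chi_\eps\zeta)\big).$$
The brackets are $O(\rho^{-1/4})$. Since $d\theta_\eps-d\theta_0=O(\eps\rho^{-2})$, outside the core they differ from $a_1$ and $b_1$ by $O(\eps\rho^{-5/4})$. There the terms of order $\eps$ in $\Theta(\Phi)-\Psi$ cancel, leaving $O(\eps^2\rho^{-5/4})$. On the core the error is $O(\eps^{3/4})$, which is the same bound.
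\end{proof}

\section{The gluing theorem}

\begin{ath}\label{glue}
For non-degenerate gluing data and all large $k$, the manifold $M_k$ carries a $G_k$-invariant Gray structure whose metric is $(1+o(1))$-bi-Lipschitz to $g_k$. In particular its volume tends to $0$.

In the cyclic case, let $G'$ be a closed subgroup with $S^1\subset G'\subset G$ for which {\rm(N1)} and {\rm(N2)} still hold. Then for large $k$ every co-closed $2$-form with $\Delta\beta=12\beta$ on this Gray manifold is $S^1$-invariant, and it is a multiple of the fundamental form if it is invariant under the lifts of $G'$.
\end{ath}
\begin{proof}
We work with $g_k$ and multiply the volume measures of $M_k$ and $Z_\eps$ by $k$. Constants are independent of $k$. Put $\omega_k=\omega_\Psi$, and let $\hat\varpi$ be $\varpi$ normalized in $L^2(Z_\eps)$.

Let $\|a\|_{8,2}$ be the $L^8$ norm on $\Sigma$ of the fibrewise $L^2$ norm of $a$ on the tube. With H\"older norms taken in the charts, set
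$$\|a\|=\|a\|_2+\|a\|_{8,2}+\|\rho^{7/4}a\|_{C^{1/2}} .$$
We need two lemmas, which are proved after the theorem.

\begin{elem}\label{spec}
Let $u_k$ be co-closed $p$-forms on $M_k$, $p\le2$, which are $\iota$-invariant in the dihedral case. Suppose that $\|u_k\|_2\le1$ and
$$\|(\delta d-\Lambda)u_k+c_k\omega_k\|_2\to0,\qquad c_k\to c,$$
where the term $c_k\omega_k$ is absent if $p<2$. Then along a subsequence:
\begin{itemize}
\item[(a)] $u_k$ converges in $L^2_{\rm loc}$ away from $\Sigma$ to a smooth $S^1$-invariant co-closed form $u$ on $M$, with $(\Delta-\Lambda)u+c\,\omega=0$;
\item[(b)] the fibrewise products of $u_k$ with $\hat\varpi$ converge weakly on $\Sigma_1$ to a function $f$ with $\Delta f=\Lambda f$ (we put $f=0$ if $p<2$);
\item[(c)] if $u=0$ and $f=0$, then $\|u_k\|_2\to0$.
\end{itemize}
\end{elem}

\begin{elem}\label{reg}
If $a$ is a closed $3$-form of weight $3$ and $d(\star a-e)=c\,dt\w\Psi$, then $\|a\|\le C(\|e\|+\|a\|_2+|c|)$.
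\end{elem}

Consider the self-adjoint operator
\begin{equation}\label{border}
(\beta,c)\mapsto\big((\delta d-12)\beta+c\,\omega_k,\ \la\beta,\omega_k\ra_{L^2}\big)
\end{equation}
on pairs of a $G_k$-invariant co-closed $2$-form and a constant. Its inverse is bounded in $L^2$ uniformly in $k$. Otherwise Lemma \ref{spec} applies to a sequence with $\|u_k\|_2+|c_k|=1$. Pairing the limit equation with $\omega$ gives $c=0$. The limit $u$ is $G$-invariant and orthogonal to $\omega$, so it vanishes by (N1). Since $\gamma^*\varpi=\sgn(\gamma)\varpi$ over $\Sigma_1$, (N2) gives $f=0$. This contradicts (c).

In the same way, on invariant forms, $\delta d-4$ is uniformly invertible on $1$-forms, and $\Delta$ is uniformly invertible on functions of mean zero.

A right-hand side $\delta e'$ is reduced to one in $L^2$ by subtracting $v=(\delta d+1)^{-1}\delta e'$, which satisfies $\|v\|_2+\|dv\|_2\le2\|e'\|_2$. Therefore (\ref{c3}), (\ref{c2}) and Lemma \ref{reg} give the following two facts about invariant forms.
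\begin{itemize}
\item[(A)] There is a linear map $e\mapsto(a,c)$ solving $da=0$ and $d(\star a-e)=c\,dt\w\Psi$, with $\|a\|+|c|\le C\|e\|$.
\item[(B)] If $\gamma$ is a closed $1$-form of weight $0$ or a closed $2$-form of weight $1$, and $\star\gamma-e$ is closed with $e$ of the same weight as $\star\gamma$, then $\|\gamma\|_2\le C\|e\|_2$.
\end{itemize}

Now let $e=\Theta(\Phi)-\Psi$. Proposition \ref{approx} gives $\|e\|\le C\eps^2$. By (\ref{theta}),
$$\Theta(\Phi+a)=(1+f)\Psi+\alpha\w\Phi-\star a+e+R(a),$$
where $R(a)=fe+(\star-*_\Phi)a+F(a)$. On a ball $\|a\|\le C'\eps^2$ we have $\|a\|_{C^{1/2}}\le CC'\eps^{1/4}$. So $R$ is Lipschitz there for the norm $\|\cdot\|$, with a constant tending to $0$. By (A) and the contraction principle we find an invariant closed $a$ of weight $3$ in such a ball, and a constant $c$, with
$$d(\star a-e-R(a))=c\,dt\w\Psi .$$
Together with $da=0$ this is an elliptic system, so $a$ is smooth. We obtain
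$$d\Theta(\Phi+a)=\gamma\w\Psi+\beta\w\Phi,\qquad\gamma=df-c\,dt,\quad\beta=d\alpha .$$

As $\Phi+a$ is closed, the $\pi_7$-component of this form with respect to $\Phi+a$ vanishes. By (\ref{alg}), up to pointwise errors $o(1)(|\gamma|+|\beta|)$, the forms $\star\gamma$ and $\star\beta$ equal the closed forms $c_1\beta\w\Psi$ and $c_2\beta\w\Phi+c_3\gamma\w\Psi$. Then (B) forces $\gamma=\beta=0$. Thus $\Phi+a$ is torsion-free, and Lemma \ref{cone} provides the Gray structure.

It remains to prove the last assertion. On co-closed $2$-forms with zero circle average, the limits $u$ and $f$ of Lemma \ref{spec} vanish. So there the spectrum of $\delta d$ avoids a fixed interval around $12$. On forms invariant under the lifts of $G'$, the operator (\ref{border}) is uniformly invertible, so a fixed interval around $12$ contains at most one eigenvalue, counted with multiplicity.

The non-zero eigenvalues of $\delta d$ have a minimax description involving only $d$ and the $L^2$ norms \cite{do}, valid in each of these symmetry classes. They therefore change by factors $1+o(1)$ when $g_k$ is replaced by the Gray metric. The one eigenvalue allowed is accounted for by the fundamental form.
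\end{proof}

\noindent{\em Proof of Lemmas \ref{spec} and \ref{reg}.}
We begin on the product $\R^2\times Z_\eps$, with $D=d+\delta$. After Fourier transform in $y\in\R^2$, $D$ becomes a family of self-adjoint operators $D(\xi)$, affine in $\xi$, with $D(\xi)^2=|\xi|^2+D_Z^2$. Hence
$$\|(D(\xi)-i)^{-1}\|\le(1+|\xi|^2)^{-1/2},\qquad\|(D(\xi)-i)^{-1}\delta(\xi)\|\le1 .$$
Differentiating the resolvent shows that the $m$-th derivatives of the second symbol are bounded by $C_m|\xi|^{-m}$. By Mikhlin's theorem for Hilbert-valued functions \cite[Thm. 6.1.6]{bl}, $(D-i)^{-1}\delta$ is bounded on $L^p(\R^2;L^2(Z_\eps))$ for $p=2$ and $p=8$, uniformly in $\eps$.

The piece $\{|x|<s_1,\ |y-y_0|<s_1\}$ of $M_k$ embeds in such a product (with the fibre scaled by $|U|(y_0)$), and the two metrics differ by at most $Cs_1$ pointwise. Let $v$ be supported in this piece, with $dv=F_1$ and $\delta v=\delta e+F_2$ for $g_k$. Writing the second equation by means of $d*$, we obtain for the product metric
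$$(D-i)v=\delta e'+F,$$
with $|e'|\le C(s_1|v|+|e|)$ and $|F|\le C(|F_1|+|F_2|+|v|)$. We fix $s_1$ small, independently of $k$. Then $v=v'+v''$ with $v''=(D-i)^{-1}F$, and
\begin{equation}\label{split}
\begin{gathered}
\|v'\|_{p,2}\le\tfrac12\|v\|_{p,2}+C\|e\|_{p,2}\quad(p=2,8),\\
\|v''\|_2+\|\nabla_yv''\|_2+\|D_Zv''\|_2\le C\|F\|_2 .
\end{gathered}
\end{equation}

To prove Lemma \ref{reg}, write $a=d(r^3\beta)$. By (\ref{c3}),
$$3\delta\beta=\delta e_2,\qquad\delta d\beta=\delta e_3+12\beta-4e_2-c\,\omega_k .$$
Apply (\ref{split}) to cut-offs of $\beta$ and $d\beta$, and use $H^1(\R^2)\subset L^8$. This bounds the $(8,2)$-norm of $a$ on a smaller tube. Away from that tube, Schauder estimates bound $a$ in terms of $\|a\|_2$, $\|e\|$ and $|c|$. So $\|a\|_{8,2}$ is bounded as required. By H\"older's inequality, the mean of $|a|^2$ over a chart of scale $s$ is at most $Cs^{-5}s^{3/2}\|a\|_{8,2}^2$. Schauder estimates in the charts now bound $\|\rho^{7/4}a\|_{C^{1/2}}$.

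We turn to Lemma \ref{spec}. The equation bounds $\|du_k\|_2$.

(a) Away from $\Sigma$ the $u_k$ are locally bounded in $H^1$. So they are within $O(\eps)$ of their circle averages, and these subconverge. The limit satisfies the equations off $\tilde\Sigma$, and $u,du\in L^2$. In codimension $3$ there are cut-off functions whose gradients tend to $0$ in $L^2$. Hence the first-order system for $(u,du)$ holds on all of $M$.

(b) On the tube over $\Sigma_1$ consider the smooth closed form $d(V^{-1}\theta_\eps)-d\theta_0$, where $V=1+\eps/2|x|$. It differs by $O(\eps/\rho)$ from the fibre form $d(V^{-1}\theta)$, whose size is $\eps/\rho^2$ and whose $L^2$ norm is of order $\eps^{1/2}$. After normalization we get a closed form $\varpi_k=\hat\varpi+o(1)$ in $L^2$, which concentrates at $\Sigma_1$.

Let $h\in C^\infty(\Sigma_1)$. Up to $o(1)$ in $L^2$, we have $d(\chi h\varpi_k)=\chi\,dh\w\varpi_k$, and the Hodge dual of this form is $\pm\chi\,(*_\Sigma dh)\w\varpi_k$, with the same sign as on a Riemannian product. Here we use that $*$ is conformally invariant on $2$-forms of the fibre. By Stokes' theorem,
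$$\la du_k,d(\chi h\varpi_k)\ra_{L^2}=\la u_k,\chi(\Delta h)\varpi_k\ra_{L^2}+o(1).$$
The left side equals $\Lambda\la u_k,\chi h\varpi_k\ra_{L^2}+o(1)$. So $\Delta f=\Lambda f$ weakly.

(c) Let $v$ be a cut-off of $u_k$ to one of finitely many pieces as above. By (\ref{split}) with $e=0$, we have $\|v\|_2^2\le2|\la v,v''\ra|$. Lemma \ref{fibre} gives
$$|\la v,v''-\Pi v''\ra|\le C\|\rho v\|_2,$$
which tends to $0$ because $u=0$.

On an Atiyah--Hitchin piece $\Pi v''=0$, by $\iota$-invariance. On a Taub--NUT piece, $\la v,\Pi v''\ra$ vanishes for $p<2$. For $p=2$ it equals $\la v,h_k\hat\varpi\ra$, with functions $h_k$ bounded in $H^1(\R^2)$ and hence precompact in $L^2_{\rm loc}$. This tends to $0$ because $f=0$. \hfill$\square$

\section{Connected sums of $S^3\times S^3$}

We write the homogeneous Gray manifold $M=S^3\times S^3$ as the set of classes $[g_1,g_2,g_3]$ in $\Sp_1^3$ modulo diagonal right multiplication. The group $\Sp_1^3/\pm1$ acts on the left. A tangent vector with $g_l^{-1}\dot g_l=\xi_l$ is represented by
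$$\xi_1+\zeta\xi_2+\zeta^2\xi_3\in\R^3\otimes\mathbb C,$$
where $\zeta$ is a primitive cube root of unity. Then $J$ is multiplication by $\pm\sqrt{-1}$, and $g$ is $\frac49$ times the standard metric. The Laplace eigenvalues on functions are Casimir eigenvalues, and lie in $\frac32\Z$ \cite{ms}.

\begin{elem}\label{n1}
On $S^3\times S^3$, every co-closed $2$-form with $\Delta\beta=12\beta$ is a multiple of $\omega$.
\end{elem}
\begin{proof}
The form $r^3\beta$ is harmonic on the cone, and so is its $\pi_7$-component. This component corresponds to the $1$-form $\Xi=r^2(u\,dt+Y)$, where $u=\la\beta,\omega\ra$ and $Y(X)=\la\beta,X\ip\psi^+\ra$. The divergence of $\Xi$ is harmonic of weight $0$, hence constant. We make it vanish by subtracting a multiple of $\omega$ from $\beta$.

Then $d\Xi=d(r^2Y')$ is co-closed, where $Y'=Y-\frac12du$. This means $\delta dY'=10Y'$, so $Y'$ is a Killing form. It follows that $r^2u$ is harmonic, that is $\Delta u=14u$, and so $u=0$.

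Killing fields satisfy $dJY=-3Y\ip\psi^+$ \cite{ms}. Pairing with the co-closed form $\beta$ gives $Y=0$. Thus $\beta$ is primitive of type $(1,1)$, and is an infinitesimal deformation by \cite{mns}. There are none on $S^3\times S^3$ \cite{ms}.
\end{proof}

Let $T^3$ be the maximal torus generated by $\qi$ in the three factors. Let $T^2\subset T^3$ be the product of the freely acting circles
$$S^1=\{(e^{\qi\phi},1,1)\},\qquad K=\{(1,e^{\qi\phi},e^{2\qi\phi})\},$$
and put $Q'=M/S^1$. Consider the commuting involutions
$$\sigma=(\qj,\qj,\qj),\qquad\sigma'=(\qi,\qk,\qk),\qquad\tau=\sigma\sigma'.$$
Both $\sigma$ and $\sigma'$ reverse $K$, while $\sigma$ reverses $S^1$ and $\sigma'$ preserves it. Put $G'=\la T^2,\sigma\ra$ and $G=\la G',\sigma'\ra$.

The $T^3$-orbits are classified by the unit vectors $n_l=g_l^{-1}\qi g_l$ up to simultaneous rotation. The torus $T^2$ acts freely, except on the two orbits $n_3=-n_2=\pm n_1$, where the stabilizer is $\Z_3$.

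Fix $g_1$ with $n_1=\qk$. The curve $c(\phi)=[g_1,e^{\qk\phi/2},1]$ is fixed by $\sigma'$. We have $\tau c(\phi)\in S^1c(-\phi)$, and $c(\phi+2\pi)$ is the image of $c(\phi)$ under the half-turn of $K$.

\begin{elem}\label{tori}
For infinitely many $\phi\in(0,\pi)$ there is a $G$-invariant horizontal torus $\Sigma_\phi\subset Q'$ which meets the curve $c$ exactly at the parameters $\pm\phi$ modulo $2\pi$. These tori are pairwise disjoint, $K$ acts freely on them, and they satisfy {\rm(N2)} for $G'$.
\end{elem}
\begin{proof}
On the set $\la n_2-2n_3,n_1\ra=0$, where $T^2$ acts freely, write
$$n_2=zn_1+a,\qquad2n_3=zn_1+b,\qquad a,b\perp n_1 .$$
Put $I=\la a\times b,n_1\ra$ and $W=|a|^2+|b|^2-\la a,b\ra$. The generator of $K$ is represented by $-zn_1+\zeta a+\zeta^2b$, so its horizontal part is $\zeta a+\zeta^2b$.

Let $X$ be the vector field with $\xi_1=0$, $\xi_2=\frac12(a-2b)$ and $\xi_3=\frac12(2a-b)$. It is represented by $\frac12(\zeta-\zeta^2)(\zeta a+\zeta^2b)$, an imaginary multiple of that horizontal part. It is preserved by $T^3$ and $\tau$, and reversed by $\sigma$ and $\sigma'$. From $\dot n_l=2n_l\times\xi_l$ we see that its flow preserves our set, with
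$$\dot z=-2I,\qquad\dot a=z\,n_1\times(a-2b),\qquad\dot b=z\,n_1\times(2a-b).$$
Each closed orbit modulo $T^2$ therefore sweeps out an embedded horizontal torus in $Q'$.

These equations give $\dot I=2zW$ and $\dot W=6zI$, and they show that $z^2+2\la a,b\ra$ is constant. As $|a|\ne|b|$, we have $W>\sqrt3|I|$. So we can write $I=C\sinh(\sqrt{12}\,s)$ and $W=\sqrt3\,C\cosh(\sqrt{12}\,s)$ with a constant $C>0$, and then
\begin{equation}\label{pend}
\dot s=z,\qquad\ddot s=-2C\sinh(\sqrt{12}\,s),\qquad\ddot z=-4Wz .
\end{equation}

Start at $c(\phi)$, where $z=0$ and $2\la a,b\ra=4\cos\phi$. After half a period of (\ref{pend}) we have $z=0$ again, and $I$ has changed sign. So we reach a point $\mathfrak t\,\tau c(\phi)$ with $\mathfrak t\in T^3$. Let $m(\phi)$ be the class of $\mathfrak t$ in the circle $T^3/T^2$. It depends continuously on $\phi$. If it has odd order, then modulo $T^2$ the orbit passes through $\tau c(\phi)$ and is closed. It is then invariant under $\tau$, and under $\sigma'$, which fixes $c(\phi)$.

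We claim that $m$ is not constant. The circle $T^3/T^2$ is identified with $\mathrm U_1$ by $\exp(2i(2\phi_2-\phi_3))$, where $\phi_l$ are the angles in the three factors. At $c(0)$ and $c(\pi)$ the flow is tangent to $T^3$, with $2\dot\phi_2-\dot\phi_3=-3$ and $7$ respectively. There $W=3$ and $7$, so the periods of (\ref{pend}) tend to $\pi/\sqrt3$ and $\pi/\sqrt7$. Thus $m^2$ tends to the distinct limits $\exp(-2\pi i\sqrt3)$ and $\exp(2\pi i\sqrt7)$.

Hence $m(\phi)$ has odd order for infinitely many $\phi$. The conserved quantity $4\cos\phi$ shows that the resulting tori are disjoint and meet $c$ as stated.

On $\Sigma_\phi$ the fields generating $K$ and $X$ commute, are orthogonal, and have squared lengths $\frac49W$ and $\frac13W$. For $K$-invariant functions, $\Delta f=12f$ thus reads $\ddot f=-4Wf$. This is the linearization of the second equation in (\ref{pend}). One solution is $z$. Another is the derivative of $s$ with respect to the amplitude. The latter is unbounded, because the period has negative derivative with respect to the amplitude; this follows from the period integral, the potential being an even power series with positive coefficients. So $f$ is a multiple of $z$. But $z$ is even under $\sigma$, whereas (N2) concerns odd functions.
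\end{proof}

\begin{epr}\label{first}
For every $n\ge1$ there is a simply connected Gray manifold $M'$ with a free circle action $K$ and an involutive automorphism $\sigma$ reversing it, with the following properties, where $Q=M'/K$.
\begin{itemize}
\item[(a)] Condition {\rm(N1)} holds for $\la K,\sigma\ra$.
\item[(b)] $H_2(Q;\Z)=\Z^{n+1}$, and $\sigma$ acts on it by $-1$.
\item[(c)] If $n\ge2$, there is a horizontal sphere $S\subset Q$ with primitive homology class, disjoint from $\sigma S$, on which $12$ is not a Laplace eigenvalue.
\end{itemize}
\end{epr}
\begin{proof}
Choose $\phi_1<\dots<\phi_n$ as in Lemma \ref{tori}, within an interval of length $1$, and let $\Sigma$ be the union of the corresponding tori. The group $H^2(Q')=\Z$ is generated by the Euler class of $M$, on which $G$ acts by $\sgn$. Since $\sigma$ preserves each torus and its orientation, each is null-homologous. So bundles $P$ of charge $1$ exist. The finite group $G/T^2$ acts on them by $P\mapsto\gamma^*P^{\sgn\gamma}$. This is an action by translations of $\Z$, hence trivial.

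By Lemmas \ref{n1} and \ref{tori}, Theorem \ref{glue} applies to $G$ and $G'$. We take $M'=M_k$ for a large $k$. It is simply connected, because $Q'\setminus\Sigma$ is and the fibre circle shrinks over $\Sigma$.

We now lift the symmetries to $P$, and hence to $M_k$. A lift of $\sigma'$ acts on the fibre over $c(\phi)$ by a locally constant phase $\nu(\phi)$. Where $c$ meets $\Sigma$, the map $\sigma'$ is $-1$ on $T\Sigma$ and rotates the normal space by $\pi$ about $\dot c$. As the charge is odd, $\nu$ changes sign there. There are $2n$ crossings per period, so $\nu(\phi+2\pi)=\nu(\phi)$.

For any lift of the circle $K$ there is an integer $d$ with $\sigma'K(\phi)\sigma'^{-1}=K(-\phi)e^{id\phi}$. Taking $\phi=\pi$ gives $\nu(\cdot+2\pi)=(-1)^d\nu$. So $d$ is even, and we can change the lift of $K$ to make $d=0$.

This lift acts freely on $M_k$ provided $\Z_3$ acts non-trivially on the fibres over the two exceptional orbits. The weights of these actions are $\pm k$ plus constants, so at most two residues of $k$ modulo $3$ are excluded. We choose $k$ in a remaining class.

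A lift of $\sigma$ reflects the fibres over its fixed points outside $\Sigma$, so it is an involution. It acts by $-1$ on the Lie algebra of the lifted torus. Statement (a) is now the last assertion of Theorem \ref{glue}.

The Smith--Gysin sequence of $M'\to Q'$ \cite{bre} reads
$$\dots\to H^p(Q')\to H^p(M')\to H^{p-1}(Q',\Sigma)\to H^{p+1}(Q')\to\cdots .$$
The last map sends the coboundary of the class $1$ on a component of $\Sigma$ to the Poincar\'e dual of that component, which is zero. Hence $H^2(M')$ is an extension of $H^1(Q',\Sigma)=\Z^{n-1}$ by $H^2(Q')=\Z$. The involution $\sigma$ acts on it by $-1$, since it preserves each torus and reverses the fibres. Also $H^3(M')$ is torsion-free, because $H^3(Q')$ and $H^2(Q',\Sigma)$ are.

The Gysin sequence of $M'\to Q$ shows that $H^3(Q)$ injects into $H^3(M')$, and that $H^2(Q)$ is an extension of $H^2(M')$ by the Euler class. This proves (b).

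For (c), normalize the lift of $\sigma'$ so that $\nu=1$ on $(\phi_1,\phi_2)$. It is then an involution, and it fixes the sphere $\tilde S\subset M'$ lying over the arc $c[\phi_1,\phi_2]$. As it reverses $K$, the image $S\subset Q$ is horizontal and isometric to $\tilde S$. The function $I$ has a constant sign on the arc and is odd under $\sigma$, so $S\cap\sigma S=\emptyset$. Some class in $H^1(Q',\Sigma)$ takes the value $1$ on the arc. By the two sequences above, some class in $H^2(Q)$ takes the value $1$ on $S$.

The arc is a geodesic of $Q'$ normal to $\Sigma$, of length $\ell\le\frac13$. Let $x$ be its arc length and recall that $|U|=\frac23$. Up to a factor $1+o(1)$ the metric of $\tilde S$ is
$$V\,dx^2+V^{-1}|U|^2\theta_\eps^2,\qquad V=1+\frac{\eps|U|\,\ell}{2x(\ell-x)} .$$
Functions with zero circle average have Rayleigh quotient at least $(\eps|U|)^{-2}$. For invariant functions of mean zero, we use $V^{-1}\ge2x(\ell-x)/\ell^2$ and Legendre's inequality $\int x(\ell-x)f'^2\ge2\int f^2$. Their quotient is then at least $4/\ell^2\ge36$. So the first non-zero eigenvalue of $S$ exceeds $12$ for large $k$.
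\end{proof}

\begin{ath}\label{main}
For every $b\ge3$, the manifold $\#_b(S^3\times S^3)$ carries a sequence of Gray structures with volumes tending to zero. In particular, every closed $2$-connected $6$-manifold with $b_3\ne4$ carries a Gray structure.
\end{ath}
\begin{proof}
The cases $b=0,1$ are homogeneous. For $b\ge3$ write $b=2n+1-j$, with $j=0$ and $n\ge1$, or $j=1$ and $n\ge2$. Take $M'$ and $Q$ from Proposition \ref{first}, and let $\Sigma_0$ be the fixed set of $\sigma$ in $Q$. Put $\Sigma_1=\emptyset$ if $j=0$, and $\Sigma_1=S\cup\sigma S$ if $j=1$.

The involution $\sigma$ reverses the orientation of $Q$, so the Lefschetz formula gives $\chi(\Sigma_0)=-2n$. By Smith's inequality \cite{bre}, the sum of the $\Z_2$ Betti numbers of $\Sigma_0$ is at most $2n+4$, that of $Q$. Hence $\Sigma_0$ is connected of genus $n+1$, and equality holds.

By (b) we have $[\Sigma_0]=[\Sigma_1]=0$, so bundles $P$ exist. As before, $P\mapsto\sigma^*P^{-1}$ is a translation of finite order, so all of them are invariant. These are non-degenerate dihedral data for $\la K,\sigma\ra$. Theorem \ref{glue} gives Gray structures on the resulting manifolds $M_k$, with volumes tending to zero. It remains to choose $P$ and $k$ and to identify $M_k$.

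Let $X=Q/\sigma$, which is simply connected. Equality in Smith's inequality has two consequences for equivariant cohomology with $\Z_2$ coefficients. It injects into $H^*(\Sigma_0)[\mathsf t]$ by restriction, and $H^2_\sigma(Q)$ is an extension of $H^2(Q)$ by $\mathsf t^2$.

By (b), $\sigma$ lifts to an antilinear involution of every complex line bundle $\mathcal L$ on $Q$. Let $w(\mathcal L)\in H^1(\Sigma_0;\Z_2)$ be the class of its real part. The equivariant class $w_2(\mathcal L)$ restricts to $w(w+\mathsf t)=w\mathsf t$, and these classes span $H^2_\sigma(Q)$ together with $\mathsf t^2$. It follows that $w(\mathcal L)\ne0$ whenever $c_1(\mathcal L)$ is primitive.

It also follows that $H^2(X;\Z_2)=0$. Indeed, the ordinary and equivariant sequences of the pair $(X,\Sigma_0)$ show that this group injects into $H^2_\sigma(Q)$. Its image restricts into $H^2(\Sigma_0)$, while all restrictions are divisible by $\mathsf t$.

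The factor $\{1,\iota\}$ of the structure group of the Atiyah--Hitchin bundle defines a class $w_0\in H^1(\Sigma_0;\Z_2)$. Tensoring the circle bundle with $\mathcal L$ adds $w(\mathcal L)$ to it. So we can choose $P$ such that $w_0\ne0$ for all even $k$, and we take $k$ even.

Since $Q\setminus\Sigma$ is simply connected, $\pi_1(M_k)$ is generated by the fibre circle and a loop whose lift joins a point to its image under $\hat\sigma$. Both can be taken in one Atiyah--Hitchin fibre. So $M_k$ is simply connected. We now show that $H^2(M_k;\F)=0$ for every prime field $\F$, using the Leray spectral sequence of $\pi:M_k\to X$. The fibres are circles, except over $\Sigma_1/\sigma$, where they are points, and over $\Sigma_0$, where they retract onto the bolt.

First, $E_2^{2,0}=H^2(X;\F)=0$. This was shown above for $\F=\Z_2$, and follows from (b) otherwise.

Second, the bolt is null-homologous over $\F$, so $E_\infty^{0,2}=0$. To see this, take a loop in $\Sigma_0$ on which $w_0\ne0$. Over it the fibres form the mapping torus $\mathcal M$ of $\iota$, which acts antipodally on the bolt. This settles the case $\operatorname{char}\F\ne2$.

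For $\F=\Z_2$, the bolt generates $H_2(\mathcal M)=\Z_2$. Push the loop off $\Sigma_0$ in a constant direction $v_3$, and consider the torus lying over the new loop. It retracts onto the union of the equators $v_1\perp v_3$. This union has odd intersection with a section, because a section joins some $v_1$ to $-v_1$. So the torus is homologous to the bolt. It is null-homologous in $M_k$, since the new loop bounds a disc in $Q\setminus\Sigma$.

Third, $E_2^{1,1}=H^1(X,\Sigma/\sigma;\F')$, where $\F'$ is the local system orienting the circles. This group vanishes for $j=0$. For $j=1$ it is spanned by the coboundary of the class $1$ on the sphere $\bar S=\Sigma_1/\sigma$. As in the Smith--Gysin sequence, $d_2$ maps it to the Thom class of $\bar S$ in $H^3(X;\F)$. We check that this class is non-zero.

If $\operatorname{char}\F\ne2$, it pulls back to twice the Poincar\'e dual of the primitive class $[S]$. If $\F=\Z_2$, the kernel of
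$$H_2(X\setminus\Sigma_0)\cong H^3(X,\Sigma_0)\to H^3(X)$$
is spanned by a linking $\R\mathrm P^2$ of $\Sigma_0$. The class $[\bar S]$ is non-zero, since $w_2(\mathcal L)$ detects it when $\mathcal L$ has degree $1$ on $S$. It differs from $[\R\mathrm P^2]$, since $\mathsf t^2$ vanishes on $\bar S$ but not on $\R\mathrm P^2$. Thus $E_\infty^{1,1}=0$.

Therefore $M_k$ is $2$-connected. Its Euler characteristic is
$$2\chi(\Sigma_0)+2j=-4n+2j=2-2b,$$
so it is diffeomorphic to $\#_b(S^3\times S^3)$ by \cite{wa}.
\end{proof}

\section{Concluding Remarks}

The scalar curvature is $30$ in Theorem \ref{main}, so structures of different volumes are not homothetic. The volume is constant along curves of Einstein metrics with fixed scalar curvature. Hence for $b\ge3$ the moduli space of Gray structures on $\#_b(S^3\times S^3)$ has infinitely many components. The corresponding cones have holonomy exactly $G_2$ \cite{ba}.

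We have not settled the case $b=2$. It would correspond to $n=j=1$, whereas our sphere $S$ needs two distinct tori to end on. A horizontal sphere of primitive class in the manifold $Q$ with $n=1$, disjoint from its image under $\sigma$ and without the eigenvalue $12$, would complete the picture.

The problem which motivated \cite{mns}, whether some Gray structure lies in a non-trivial continuous family, also remains open. The parameter $k$ of our construction is discrete.

\end{document}
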